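\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem*{problem}{Eigenfunction Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[Minimizers for the sign uncertainty principle]{On minimizers for the sign uncertainty principle and a conjecture of Cohn and Elkies}
\author{Claude}
\date{Autonomous unpublished manuscript}

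\begin{document}

\begin{abstract}
Minimizers for the sign uncertainty principles of Bourgain, Clozel \& Kahane and of Cohn \& Gon\c calves have been identified only in a few exceptional dimensions. We construct them in all sufficiently large dimensions $d\equiv 12\pmod{16}$ for the first principle, and $d\equiv 8\pmod{16}$ for the second. The radial minimizer is unique and belongs to the Schwartz class. Its optimality follows from a new summation formula of Poisson type with positive weights. For all large $d\equiv 8\pmod{16}$, we also prove the conjecture of Cohn \& Elkies that the second principle is equivalent to the linear programming bound for sphere packing, and we show that this bound has a unique radial optimizer.
\end{abstract}

\maketitle

\section{Introduction}

Bourgain, Clozel \& Kahane \cite{BCK} discovered an uncertainty principle for the last sign changes of a function and of its Fourier transform
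\[\widehat f(\xi)=\int_{\R^d}f(z)e^{-2\pi i z\cdot\xi}\dd z.\]
Cohn \& Gon\c calves \cite{CG} later found a companion principle with the opposite sign pattern. Both reduce to the following question about eigenfunctions; see \cite{BCK,CG,GOS}. We always use continuous representatives, and write $f(r)$ for the value of a radial function at radius $r$.

\begin{problem}
Given $s\in\{+,-\}$ and $d\geq1$, minimize
\[r(g):=\inf\{r>0: g(z)\geq0\text{ for }|z|\geq r\}\]
over all nonzero, real, radial $g\in L^1(\R^d)$ with $\widehat g=sg$ and $g(0)=0$.
\end{problem}

The minimum is denoted by $\mathbb A_s(d)$. Minimizers exist and vanish at infinitely many radii \cite{CG,GOS}, but they come from a compactness argument which says little about their shape. Gon\c calves, Oliveira e Silva \& Ramos \cite{GOR} took up the question of their regularity. They proved that $\mathbb A_+(1)$ can be approached by Schwartz functions, and suggested that for $s=+$ there should always be a minimizer which is nonpositive up to its last sign change.

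The case $s=-$ is tied to sphere packing. Let $\mathbb A_{\rm LP}(d)$ be the infimum of the radii $r$ for which there is a real radial $f$, with $f,\widehat f\in L^1(\R^d)$, such that
\begin{equation}\label{eq:LP}
f(0)=\widehat f(0)=1,\qquad \widehat f\geq0,\qquad f(z)\leq0\ \text{ for }|z|\geq r.
\end{equation}
Cohn \& Elkies \cite{CE} showed that the volume of a ball of radius $\frac12\mathbb A_{\rm LP}(d)$ bounds the density of every sphere packing in $\R^d$. Taking $g=\widehat f-f$ gives $\mathbb A_-(d)\leq\mathbb A_{\rm LP}(d)$. They conjectured that equality holds, and that optimal eigenfunctions arise from optimal functions $f$ in this way \cite[Conjecture 7.2]{CE}. In physical terms, the linear programming bound should coincide with the spinless modular bootstrap bound \cite{ACHLT,HMR}.

To our knowledge, minimizers have been identified only for $(s,d)=(+,12)$ \cite{CG}, and for $s=-$ and $d\in\{1,2,8,24\}$ \cite{CE,OAI2,Vi,CKMRV17}. The conjecture is known only in the last four dimensions. In each case a lattice or a modular form supplies a summation formula, which dictates the zeros of the minimizer in advance. In high dimensions, OpenAI \cite[Chapter 1]{OAI1} recently proved that $\mathbb A_\pm(d)$ and $\mathbb A_{\rm LP}(d)$ are all asymptotic to $\sqrt d/\pi$. This does not decide whether two of them are equal, nor does it describe the minimizers.

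\subsection{Main results}
We show that the dimensions $8$, $24$ and $12$ belong to two infinite families in which these questions can be answered. Assume that
\begin{equation}\label{eq:cong}
s=-\ \text{ and }\ d\equiv8\!\!\pmod{16},\qquad\text{or}\qquad s=+\ \text{ and }\ d\equiv12\!\!\pmod{16}.
\end{equation}
In the following theorems, $d_0$ is an absolute constant. The first one provides the summation formula.

\begin{theorem}\label{thm:sum}
Assume \eqref{eq:cong} and $d\geq d_0$. There are radii $0<r_1<r_2<\cdots$, with $r_n^2=2n+2\lfloor d/16\rfloor+o(1)$ as $n\to\infty$, and weights $w_n>0$ of polynomial growth, such that every radial Schwartz function $f$ on $\R^d$ satisfies
\begin{equation}\label{eq:sum}
\widehat f(0)+sf(0)=\sum_{n\geq1}w_n\big(f(r_n)+s\widehat f(r_n)\big).
\end{equation}
\end{theorem}

This formula turns out to be extremal.

\begin{theorem}\label{thm:min}
Assume \eqref{eq:cong} and $d\geq d_0$. Then $\mathbb A_s(d)=r_1$, and the Eigenfunction Problem has a unique minimizer $g$, up to positive multiples. It is a Schwartz function. Its zeros in $[r_1,\infty)$ are a simple zero at $r_1$ and double zeros at $r_2,r_3,\ldots$ If $s=+$, then $g(r)<0$ for all $0<r<r_1$.
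\end{theorem}

The last assertion confirms the suggestion from \cite{GOR} in these dimensions. Our third result establishes the conjecture of Cohn \& Elkies in infinitely many dimensions.

\begin{theorem}\label{thm:LP}
If $d\equiv8\pmod{16}$ and $d\geq d_0$, then
\[\mathbb A_{\rm LP}(d)=\mathbb A_-(d).\]
Exactly one radial $f$ with $f,\widehat f\in L^1(\R^d)$ satisfies \eqref{eq:LP} for this value of $r$. It is a Schwartz function, and $\widehat f-f$ is the minimizer from Theorem \ref{thm:min}.
\end{theorem}

We have not computed $d_0$, and the other residue classes remain open. The radii come from a fixed point theorem, and we do not obtain a closed form for them.

The closest earlier work on the optimal radii is the numerical study \cite{ACHLT}. It found that, for $s=-$, the numbers $r_n^2/2$ follow the progression $n+(d-8)/16$, and that the agreement is unexpectedly good when $d\equiv8\pmod{16}$. In our proof, \eqref{eq:cong} is the condition under which the radii can merge with those of an Eisenstein series. Eigenfunctions whose zeros lie exactly on such progressions were constructed in \cite{FGH,HMR,Lee}, but they are not optimal for large $d$.

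The proof uses three earlier ideas. The Mellin transform on a strip, as a tool for high dimensions, comes from \cite{OAI1}. The passage from modular forms to eigenfunctions is due to Viazovska \cite{Vi}; our Lemma \ref{lem:mod} is a dimension count in the framework of \cite{CKMRV22,FGH}. The functional equations behind Lemma \ref{lem:out} are relatives of those in the interpolation theorem of \cite{CKMRV22}, whose nodes were perturbed in \cite{RS}. Our nodes are not a small perturbation of any modular family: $r_1^2\sim d/\pi^2$, while the progression starts near $d/8$. We place the first nodes at the zeros of a suitable Airy function, and prove an interpolation theorem for them by an approximate reflection argument. We then move the nodes until the derivatives disappear from the associated summation formula.

\subsection{Outline}
Theorem \ref{thm:sum} is proved in \S\ref{sec:sum}, and Theorems \ref{thm:min} and \ref{thm:LP} in \S\ref{sec:min}. Both sections depend on three lemmata, whose proofs are deferred to \S\ref{sec:lem}.

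\subsection{Notation}
Set $k=d/2$, $\alpha=\lfloor k/8\rfloor$ and $\e(z)=e^{2\pi iz}$. By \eqref{eq:cong}, $i^k=-s$. For $\kappa=\pm1$, let $\E_\kappa$ be the space of real radial $f\in L^1(\R^d)$ with $\widehat f=\kappa i^kf$. Thus $\E_-$ consists of the $s$-eigenfunctions, for either $s$. We consider $\E_+$ only when $s=-$.

From now on, radial functions are regarded as functions of $x=r^2/2$. To $f$ we attach
\[F(x)=x^{k-1}f(x),\qquad \F(y)=xF(x),\quad\text{where } y=\log(2\pi x/k).\]
Then $\widehat f(0)=\frac{(2\pi)^k}{\Gamma(k)}\int_0^\infty F\dd x$ and $\int_0^\infty F\dd x=\int_\R\F\dd y$.

We first fix a small $\gamma>0$, then a large even integer $A$, and finally let $k$ be large. Set
\[V=k^\gamma,\qquad a=V^{-4},\qquad\rho=a/V,\qquad\delta=10^{-4}.\]
The letters $C,c$ denote positive absolute constants; in particular they do not depend on $\gamma$ or $A$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\gamma$ and $A$. We write $X\lessapprox Y$ if $X\lesssim V^CY$, and $X\approx Y$ if $X\lessapprox Y\lessapprox X$. We choose $\gamma$ so that all the factors $V^C$ which occur are at most $k^{1/1000}$.

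Finally, $\la x\ra=1+x/k$ and $[F]=\max(|F|,|F'|,|F''|)$. For $B\in\{3,3A/2\}$, let
\[\|f\|_B=\sup_{x>0}\,\la x\ra^{-B-2}[F](x),\qquad \|f\|=\|f\|_{3A/2}.\]

\section{Proof of Theorem \ref{thm:sum}}\label{sec:sum}

\subsection{Sampling at the integers}
Let $f\in\E_\kappa$, and set $\Phi(\tau)=\int_0^\infty F(x)\e(\tau x)\dd x$ for $\Im\tau\geq0$. The Fourier transform of the Gaussian $\e(\tau x)$ is $(i/\tau)^k\e(-x/\tau)$. Hence
\begin{equation}\label{eq:Phi}
\Phi(\tau)=\kappa\tau^{-k}\Phi(-1/\tau),\qquad|\Phi(\tau)|\leq\|F\|_{L^1}\min(1,|\tau|^{-k}).
\end{equation}
In particular $F$, extended by zero to $\R$, has $k-2$ bounded continuous derivatives.

Let $\nu_j=\sum_{m/n\in\mathbb Q/\Z}n^{-k}\e(mj/n)=1+O(2^{-k})$, where fractions are in lowest terms with $n\geq1$. These are the normalized coefficients of the Eisenstein series of weight $k$. We have
\begin{equation}\label{eq:Eis}
\lim_{t\to0^+}\sum_{j\geq1}\nu_jF(j)e^{-2\pi jt}=\int_0^\infty F\dd x\qquad(f\in\E_-).
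\end{equation}
Indeed, by Poisson summation and \eqref{eq:Phi}, the limit is the absolutely convergent sum $\sum_{m/n\in\mathbb Q}n^{-k}\Phi(m/n)$. The terms at $m/n$ and $-n/m$ cancel, leaving $\Phi(0)$.

To describe decay, define
\[K(x)=\max_{t>0}t^{-k}e^{-\pi/t-2\pi xt},\qquad\omega(x)=\frac{K(x)}{K(0)},\]
\[\K(x)=\frac1{K(0)}\int_0^{1/4}t^{-k}e^{-\pi/t-2\pi xt}\dd t.\]
The maximum is attained at the positive root $t_x\asymp1/(k+\sqrt x)$ of $2\pi xt^2+kt=\pi$, and $\omega'/\omega=-2\pi t_x$. So $\omega$ decreases faster than any power. Restricting the integral to $[t_x,t_x+t_x^2]$ for the lower bound, we get
\begin{equation}\label{eq:K}
\frac{c\,\omega(x)}{k^2+x}\leq\K(x)\leq\omega(x),\qquad[\K]\leq C\K,\qquad\omega(x)\asymp e^{-2\pi^2x/k}\ \ (x\leq k^{3/2}).
\end{equation}

\begin{lemm}\label{lem:out}
Let $f\in\E_\kappa$, and set $\s_j=|F(j)|+|F'(j)|$ for $j\geq1$.
\begin{itemize}
\item[(a)] $\|f\|_B\lesssim k^2\sum_j\s_j\la j\ra^{-B}$.
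\item[(b)] Let $\mu\in\{0,1\}$, and suppose that $\s_j\leq\la j\ra^{-A}\omega(j)^\mu$ for all $j$. Then
\[\big[F-\mathfrak c\,\K\sin^2(\pi\,\cdot)\big](x)\lesssim x^C\la x\ra^{-A}\omega(x)^\mu\qquad(x\geq k\log^2k)\]
for a real number $\mathfrak c=O(k^C)$, which is zero unless $(\kappa,\mu)=(-1,1)$.
\end{itemize}
\end{lemm}

\begin{lemm}\label{lem:mod}
For every integer $m\geq k$, the Schwartz functions in $\E_\kappa$ with $f(j)=f'(j)=0$ at all integers $j>m$ form a space of dimension at least $2(m-\alpha)$.
\end{lemm}

\subsection{The nodes}\label{ssec:nodes}
For $|\Im p|<1$, set
\[\lambda(p)=\log\Big(p\coth\frac{\pi p}2\Big),\qquad\Lambda(p)=\int_0^p\lambda,\qquad S(p)=p\lambda(p)-\Lambda(p).\]
Then $S'=p\lambda'=1-\pi p/\sinh\pi p$. The expansion $e^{\lambda(p)}=\frac2\pi+\frac4\pi\sum_{n\geq1}\frac{p^2}{p^2+4n^2}$ gives
\begin{equation}\label{eq:Pick}
\Im\lambda(v+iu)\geq\frac{c\,uv}{(1+v)^2}\qquad(v\geq0,\ 0\leq u<1).
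\end{equation}
Fix a small absolute constant $b_0>0$, and call $\{|\Im p|\leq b_0\}$ the \emph{thin strip}. There, $\lambda'(p)/p$ has modulus $\asymp(1+|p|)^{-2}$ and argument at most $\frac1{100}$ in absolute value. The image of the thin strip under squaring is convex. Integrating $\mathrm d\lambda/\mathrm d(p^2)$ along segments, we obtain
\begin{equation}\label{eq:Z}
\lambda(q)-\lambda(p)=(q^2-p^2)Z,\qquad|\arg Z|\leq\tfrac1{100},\qquad \frac c{(1+|p|+|q|)^2}\leq|Z|\leq C.
\end{equation}
So the substitution $y=\lambda(p)$ identifies even holomorphic functions of $p$ in the thin strip with holomorphic functions of $y$.

Each $x>0$ corresponds to exactly one $p\in i(0,1)\cup[0,\infty)$, and we use $x,y,p$ interchangeably. The point $p=0$ is $x=k/\pi^2$. As $p\to+\infty$,
\[2\pi x/k=p+O(e^{-2p}),\qquad S(p)=p-\pi/4+O(e^{-2p}).\]
In particular $\omega(x)\asymp e^{-\pi\Re p}$ for $x\leq k^{3/2}$.

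The main phase $kS$ needs a bounded correction. For $0<\Im p<1$, let
\[\Omega(p)=\exp\int_\R\frac{\log S'(t)\dd t}{\cosh\pi(p-t-i/2)},\qquad
\B(p)=\begin{cases}1&\text{if }s=-,\\[2pt] \dfrac{\cosh\pi p}{1-i\sinh\pi p}&\text{if }s=+.\end{cases}\]
Thus $\Omega$ is the outer function with modulus $S'(\Re p)$ on both boundary lines. It is positive on the imaginary axis. Moreover $\Omega(i-p)=\Omega(p)$ and $\B(i-p)=i^k\B(p)$. By Schwarz reflection, the formula
\[e^{i\vartheta}=\B\cdot(-\Omega/S')^{1/2},\qquad\vartheta(0)=0,\]
defines an odd holomorphic function $\vartheta$ in the thin strip, real on $\R$. Shifting the path of integration near $\Re p$ shows that $\log\Omega=O(e^{-2\Re p})$ there as $\Re p\to+\infty$. Between the positive imaginary axis and $+\infty$, the argument of $-S'$ changes by $-\pi$, and that of $\B$ by $0$ or $\pi/2$. Therefore $\vartheta=\vartheta_\infty+O(e^{-2\Re p})$, where $\vartheta_\infty=\pi/2$ if $s=-$, and $\vartheta_\infty=\pi$ if $s=+$. In both cases \eqref{eq:cong} yields
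\begin{equation}\label{eq:match}
kS+\vartheta=2\pi\big(x-\alpha-\tfrac14\big)+O(ke^{-2\Re p}).
\end{equation}

Let $\xi=(3S/4)^{1/3}$. This is an odd holomorphic function in the thin strip, and $\xi/p$ and $\xi'$ have small argument. Define
\[\zeta=k^{2/3}\xi^2+k^{-1/3}\frac{\vartheta}{2\xi}.\]
As in \eqref{eq:Z}, $\zeta$ is a univalent function of $y$. It is real for real $y$, and $|\mathrm d\zeta/\mathrm dy|\asymp k^{2/3}|p/\xi|$. Also
\begin{equation}\label{eq:zeta}
\tfrac43\zeta^{3/2}=kS+\vartheta+O(V^C/k)\qquad(|p|\geq a).
\end{equation}

We use the standard asymptotics of the Airy functions \cite[\S\S9.7, 9.9]{DLMF}. If $-\iota_n$ is the $n$-th zero of $\Ai$, then
\[\tfrac43\iota_n^{3/2}=2\pi(n-\tfrac14)+O(1/n),\qquad\pi\Ai'(-\iota_n)^2=\iota_n^{1/2}(1+O(1/n)).\]
Define the \emph{Airy nodes} $y_n^*$ and their weights $h_n^*$ by
\[\zeta(y_n^*)=\iota_n,\qquad 1/h_n^*=\Ai'(-\iota_n)^2\,\frac{\mathrm d\zeta}{\mathrm dy}(y_n^*).\]
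Let $n_0=\lfloor k\log^2k\rfloor$. The \emph{base nodes} and their weights are
\[(y_n^\circ,h_n)=(y_n^*,h_n^*)\ \ (n\leq n_0),\qquad(y_n^\circ,h_n)=\Big(\log\frac{2\pi(n+\alpha)}k,\ \frac{\nu_{n+\alpha}}{n+\alpha}\Big)\ \ (n>n_0).\]
By \eqref{eq:match}, \eqref{eq:zeta} and their derivatives, the two definitions nearly agree:
\begin{equation}\label{eq:close}
|y_n^*-y_n^\circ|+|h_n^*-h_n|\lessapprox h_n/k.
\end{equation}
Call a sequence of nodes $(y_n)$ \emph{admissible} if
\[|y_n-y_n^\circ|\leq\epsilon_nh_n,\qquad\text{where }\epsilon_n=k^{-2/5}\la n\ra^{-A}.\]
Write $x_n,p_n$ for the corresponding values of $x,p$. Set $I_n=[y_{n-1},y_{n+1}]$, with $I_1=(-\infty,y_2]$. Then
\begin{equation}\label{eq:gaps}
h_n\asymp y_{n+1}-y_n\asymp\frac1{kp_n},\qquad p_1\asymp k^{-1/3},\qquad p_n=\frac{2\pi n}k+O(1).
\end{equation}

Fix values $V_0\in[V-1,V]$ and $V_1\in[5V,5V+1]$ of $p$ at which $\frac23\zeta^{3/2}\in\frac\pi4+\pi\Z$. They lie about halfway between consecutive nodes. The function
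\[P=4\pi k^{1/3}\frac{\xi}{\lambda'}\Ai(-\zeta)^2\prod_{p_n<V_1}\Big(\frac{y-y_n}{y-y_n^*}\Big)^2\]
is holomorphic in the thin strip and nonnegative for real $y$. For $|\Re p|\leq V_1$, its only zeros are double zeros at the nodes. The product is $1+O(V^Ck^{-2/5})$, provided that we omit the factor of $y_n$ when $|y-y_n|\leq ch_n$. Also $\Im\zeta^{1/2}\gtrapprox k^{1/3}$ when $\Im p\geq a$ and $|\Re p|\leq V_1$. The Airy asymptotics therefore give
\begin{align}
-i\lambda'e^{i(kS+\vartheta)}P&=1+O(V^Ck^{-2/5})&&(|\Re p|\leq V_1,\ a\leq\Im p\leq4a),\label{eq:P1}\\
|P|&\approx|e^{-ikS}|&&(|\Re p|\in\{V_0,V_1\},\ 0\leq\Im p\leq4a),\label{eq:P2}\\
P&\approx kh_n^{-1}(y-y_n)^2&&(0\leq p\leq V_1,\ y_n\text{ the nearest node}).\label{eq:P3}
\end{align}
They also give $P\geq e^{-Cka^3}$ on $[\lambda(2ia),\lambda(0)]$, and
\begin{equation}\label{eq:P4}
|P|\lessapprox kh_n\quad\text{within complex distance $h_n$ of }I_n\cap[\lambda(ia),\lambda(V_1)].
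\end{equation}

The next lemma is the main estimate of the paper. To state it, write $\ch=\cosh\pi p$ and $\ch_n=\cosh\pi p_n$, and set
\[Q_-=\frac{\ch}{\ch^2-\ch_1^2},\qquad Q_+=\frac{\ch_1}{\ch^2-\ch_1^2},\]
\[\sigma_n=|\F(y_n)|+h_n|\F'(y_n)|,\qquad|\F|_n=\max_{0\leq l\leq2}\,h_n^l\sup_{I_n}|\F^{(l)}|.\]
Let $X\asymp kV$ be the value of $x$ at $p=V$.

\begin{lemm}\label{lem:in}
Let the nodes be admissible, and let $f\in\E_\kappa$.
\begin{itemize}
\item[(a)] If $\kappa=-1$ and $p_m\leq V$, then
\[|\F|_m\lessapprox\sum_{p_n<V_1}\frac{\sigma_nh_m}{h_m+|y_m-y_n|}e^{-\pi|p_m-p_n|}+e^{-9V}\|f\|.\]
\item[(b)] Suppose that $\kappa=-1$ and $\|f\|\leq k^{O(1)}$. If $\sigma_j=1$ for one $j$ with $p_j\leq V/8$, and all other $\sigma_n$ vanish, then
\[\Big|\sum_{p_n<V_0}h_n^*\F(y_n^*)-\int_{-\infty}^{\lambda(V_0)}\F\dd y\Big|\lessapprox k^{-3/2}.\]
\item[(c)] Suppose that $\F(y_1)=0$, and $\sigma_n=0$ for $n\geq2$. Define $\ell=\ell(f)$ by $\F'(y_1)=\ell\,(PQ_\kappa)'(y_1)$. Let $\mathfrak m=0$ if $\kappa=-1$, and $\mathfrak m=|\F(\lambda(V_0))|$ if $\kappa=1$. Set
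\[\mathfrak e(x)=k^{-1/4}|\ell|\,\omega(x)+e^{-5V}\|f\|+k\,\mathfrak m.\]
Then
\begin{align}
[F](x)&\lesssim k^C\mathfrak e(x)&&(0<x\leq X),\label{eq:c1}\\
|\F-\ell PQ_\kappa|&\lesssim P\,\mathfrak e(x)&&(\lambda(2ia)\leq y\leq\lambda(V)),\label{eq:c2}\\
|\varpi(u)\F(\lambda(iu))-\ell\,(Q_\kappa/\B)(iu)|&\lessapprox\mathfrak e(0)&&(2a\leq u\leq1-\delta),\label{eq:c3}
\end{align}
where $\varpi(u)>0$ does not depend on $f$ or $\kappa$.
\end{itemize}
\end{lemm}

\subsection{Construction of the formula}
In this subsection, $p_n$, $I_n$, $\sigma_n$ and $|\F|_n$ refer to the base nodes. There are three steps.

\medskip\noindent\textit{Step 1. Every $f\in\E_-$ satisfies
\begin{equation}\label{eq:samp}
\|f\|_B\lesssim k^C\sum_n\sigma_n\la n\ra^{-B}.
\end{equation}
Moreover, any finitely supported data $(\F(y_n^\circ),h_n\F'(y_n^\circ))_{n\geq1}$ are attained by a Schwartz function in $\E_-$.}

We estimate the terms in Lemma \ref{lem:out}(a). For $j>n_0+\alpha$, we have $\s_j\lesssim\sigma_{j-\alpha}$. Each smaller $j$ corresponds to a point of some $I_m$ with $m\leq n_0$ and $\la m\ra\asymp\la j\ra$, so that $\s_j\lesssim k^C|\F|_m$. Apply Lemma \ref{lem:in}(a), and use $\la m\ra^{-B}e^{-\pi|p_m-p_n|}\lesssim\la n\ra^{-B}$. This gives \eqref{eq:samp} with an extra term $k^Ce^{-9V}\|f\|$, which can be absorbed because $\|f\|\leq\|f\|_B<\infty$.

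For $m>n_0+\alpha$, sampling at the first $m-\alpha$ nodes maps the space in Lemma \ref{lem:mod} to $\R^{2(m-\alpha)}$. This map is injective by \eqref{eq:samp}, hence surjective. Step 1 follows.

\medskip
Let $\mathbf a_j,\mathbf b_j\in\E_-$ have data $(1,0)$ and $(0,1)$ at the $j$-th node, and zero at all the others. Given real sequences with $|\eta_n|,|\beta_n|\leq\epsilon_n$, define for $f\in\E_-$
\[\D(f)=\sum_{n\geq1}\Big(h_n(1+\eta_n)\F(y_n^\circ+h_n\beta_n)-\nu_{n+\alpha}F(n+\alpha)\Big)-\sum_{j=1}^\alpha\nu_jF(j).\]
We want to make $\D$ vanish. Let $\D_0$ be the functional for $\eta=\beta=0$; its terms with $n>n_0$ are zero. By \eqref{eq:gaps},
\begin{equation}\label{eq:conv}
h_n|\F|_n\lesssim k^C\la n\ra^{B+2}\|f\|_B.
\end{equation}
So the series converges, and $\D$ is continuous for $\|\cdot\|_3$. Taylor's formula gives
\begin{equation}\label{eq:Taylor}
\D(f)=\D_0(f)+\sum_nh_n\big(\eta_n\F(y_n^\circ)+\beta_nh_n\F'(y_n^\circ)\big)+\D_2(f),
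\end{equation}
where $|\D_2(f)|\leq T(f):=2\sum_nh_n\epsilon_n^2|\F|_n$.

\medskip\noindent\textit{Step 2. If $f\in\{\mathbf a_j,\mathbf b_j\}$, then $|\D_0(f)|+T(f)\leq h_j\epsilon_j$.}

By \eqref{eq:gaps} and \eqref{eq:samp}, $h_j\epsilon_j\gtrsim k^{-7/5}\la j\ra^{-A-1}$ and $\|f\|_B\lesssim k^C\la j\ra^{-B}$. Note also that $\la n_0\ra^{O(1)}\lesssim k$.

Suppose that $p_j>V/2$. Then \eqref{eq:conv} with $B=3A/2$ gives $|\D_0(f)|+T(f)\lesssim k^C\la j\ra^{-3A/2}$. Since $\la j\ra\gtrsim k^\gamma$, this suffices when $A$ is large.

Now let $p_j\leq V/2$. We have
\[h_n\lesssim k^{-2/3},\qquad\epsilon_ne^{-\pi|p_n-p_j|}\lesssim\epsilon_j,\qquad\sum_{p_n\leq V}\frac{h_n}{h_n+|y^\circ_n-y^\circ_j|}\lesssim\log k.\]
Hence Lemma \ref{lem:in}(a) gives
\begin{equation}\label{eq:l1}
\sum_{p_n\leq V}h_n|\F|_n\lessapprox k^{-2/3},\qquad\sum_{p_n\leq V}h_n\epsilon_n^2|\F|_n\lessapprox k^{-16/15}\epsilon_j.
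\end{equation}
By \eqref{eq:conv} with $B=3$, the rest of $T(f)$ is $O(k^CV^{6-2A})$. Since $h_j\gtrapprox1/k$ and $\epsilon_j\gtrsim k^{-2/5}V^{-A}$, we obtain $T(f)=o(h_j\epsilon_j)$.

It remains to bound $\D_0(f)$, which involves only points with $\Re p\leq7\log^2k$. If $\log^3k<p_j\leq V/2$, then Lemma \ref{lem:in}(a) gives $|\D_0(f)|\leq e^{-p_j}=o(h_j\epsilon_j)$.

Finally, let $p_j\leq\log^3k$. The integer samples $\s_i$ are at most $k^{O(1)}$, and vanish for $i>k\log^3k$. By Lemma \ref{lem:out}(b), $|F(x)|\leq e^{C\log^3k}\omega(x)$ for $x\geq X/2$. By \eqref{eq:Eis},
\[\D_0(f)=\sum_nh_n\F(y_n^\circ)-\int_\R\F\dd y,\]
and the range $p>V_0$ contributes $O(e^{-V})$. In the remaining sum, replace the base nodes and weights by the Airy ones. By \eqref{eq:close} and \eqref{eq:l1}, this costs $\lessapprox k^{-5/3}$. Lemma \ref{lem:in}(b) now gives $|\D_0(f)|\lessapprox k^{-3/2}$, whereas $h_j\epsilon_j\geq k^{-7/5-o(1)}$. This completes Step 2.

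\medskip\noindent\textit{Step 3. The fixed point.}
Consider the map
\[(\eta,\beta)\longmapsto\Big(-h_j^{-1}(\D_0+\D_2)(\mathbf a_j),\ -h_j^{-1}(\D_0+\D_2)(\mathbf b_j)\Big)_{j\geq1}.\]
By Step 2, it sends the compact convex set $\prod_j[-\epsilon_j,\epsilon_j]^2$ to itself. It is continuous in the product topology, by dominated convergence. The Schauder--Tychonoff theorem provides a fixed point. There, \eqref{eq:Taylor} shows that $\D(\mathbf a_j)=\D(\mathbf b_j)=0$ for all $j$.

For any $f\in\E_-$, the sequence $\sigma_n/n$ is bounded. So \eqref{eq:samp} shows that the span of the $\mathbf a_j,\mathbf b_j$ is dense in $\E_-$ for $\|\cdot\|_3$. Hence $\D=0$ on $\E_-$. Put
\[y_n=y_n^\circ+h_n\beta_n,\qquad r_n=\sqrt{2x_n},\qquad w_n=\frac{(2\pi)^k}{\Gamma(k)}h_n(1+\eta_n)x_n^k>0.\]
These nodes are admissible, so $x_n-n-\alpha\to0$. By \eqref{eq:Eis}, the identity $\D=0$ reads
\begin{equation}\label{eq:Abel}
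\widehat f(0)=\lim_{t\to0^+}\sum_{n\geq1}w_nf(x_n)e^{-2\pi(n+\alpha)t}\qquad(f\in\E_-).
\end{equation}
For a real radial Schwartz function $f$, apply this to $f+s\widehat f$ to obtain \eqref{eq:sum}. The complex case follows by linearity. This proves Theorem \ref{thm:sum}.

\section{Proofs of Theorems \ref{thm:min} and \ref{thm:LP}}\label{sec:min}

Given admissible nodes, let $\mathcal Z_\kappa$ be the space of $f\in\E_\kappa$ which vanish at $x_1$, and vanish together with $f'$ at $x_2,x_3,\ldots$ We proceed in five steps.

\medskip\noindent\textit{Step 1. Let $f\in\mathcal Z_\kappa$ and $\mu\in\{0,1\}$. If $H:=\sup_x[F](x)/\omega(x)^\mu$ is finite, then $H\lesssim k^C|\ell(f)|$.}

Every integer $j>n_0+\alpha$ lies within $2\epsilon_{j-\alpha}$ of a double zero. Together with the trivial bound for smaller $j$, this gives $\s_j\lesssim kH\la j\ra^{-A}\omega(j)^\mu$. For $x\geq X/2$ we have $\la x\ra\gtrsim x^{\gamma/2}$. So Lemma \ref{lem:out}(b) yields
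\begin{equation}\label{eq:far}
\big[F-\mathfrak c\,\K\sin^2(\pi\,\cdot)\big](x)\leq Hx^{-L}\omega(x)^\mu\qquad(x\geq X/2),
\end{equation}
where $L$ is as large as we please, by the choice of $A$.

If $\kappa=1$, then $\mathfrak c=0$, and so $\mathfrak m\lesssim k^{1-L}H\omega(X)^\mu$. Also $\|f\|\leq H$ and $\omega(X)\asymp e^{-\pi V}$. For either $\kappa$, \eqref{eq:c1} now gives
\[[F]\lesssim k^C\big(|\ell|+k^{-L}H\big)\,\omega^\mu\quad\text{on }(0,X].\]
If $\mathfrak c\neq0$, then $\mu=1$. In that case, evaluating \eqref{eq:far} at a half-integer in $[X-1,X]$ and using \eqref{eq:K} gives $|\mathfrak c|\lesssim k^C(|\ell|+k^{-L}H)$. Thus $H\lesssim k^C(|\ell|+k^{-L}H)$ in all cases, and the last term can be absorbed.

\medskip\noindent\textit{Step 2. The space $\mathcal Z_\kappa$ is spanned by a Schwartz function with $\ell=1$ and $[F]\lesssim k^C\omega$.}

For $\mu=0$, the quantity $H$ is always finite. So $\ell$ is injective on $\mathcal Z_\kappa$, and we only need existence.

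Replace $y_n$ by $y_n^\circ$ for $n>m$, where $m$ is large. The new nodes are admissible, and $P$ is unchanged. Imposing $2m-1$ linear conditions on the space of dimension at least $2m$ given by Lemma \ref{lem:mod}, we find a nonzero function $f_m$ with the required zeros at the new nodes. It has finitely many nonzero samples $\s_j$, so $[F_m]/\omega$ is bounded by Lemma \ref{lem:out}(b). By Step 1 we may normalize $\ell(f_m)=1$, and then $[F_m]\lesssim k^C\omega$ uniformly in $m$.

Since $\widehat{f_m}=\pm f_m$, this uniform rapid decay also bounds all derivatives of $f_m$ on $\R^d$. A subsequence therefore converges in $L^1$, and locally with all derivatives. The limit lies in $\mathcal Z_\kappa$, has $\ell=1$, and obeys the same bound. It and its Fourier transform decay rapidly, so it is a Schwartz function.

\medskip
From now on, use the nodes constructed in \S\ref{sec:sum}. Let $g\in\mathcal Z_-$ and, when $s=-$, $\tilde g\in\mathcal Z_+$ be the functions from Step 2. By \eqref{eq:Abel}, $g(0)=0$. Let $x_\delta\leq\delta k$ correspond to $p=i(1-\delta)$.

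\medskip\noindent\textit{Step 3. On $(x_1,\infty)$, the functions $g$ and $g\pm\tilde g$ are positive, apart from zeros of order two at the nodes. On $[x_\delta,x_1)$, we have $g<0$ if $s=+$, and $g+\tilde g<0<g-\tilde g$ if $s=-$.}

Let $f$ be $g$, $g+\tilde g$ or $g-\tilde g$. Correspondingly, let $Q$ be
\[Q_-=\frac{\ch}{\ch^2-\ch_1^2},\qquad Q_-+Q_+=\frac1{\ch-\ch_1}\qquad\text{or}\qquad Q_--Q_+=\frac1{\ch+\ch_1}.\]
By Steps 1 and 2, both $g$ and $\tilde g$ have $\mathfrak e(x)\lesssim k^{-1/4}\omega(x)$ for $x\leq X$. On $[\lambda(2ia),\lambda(V)]$ we have $|Q|\gtrsim\omega$, so \eqref{eq:c2} gives
\begin{equation}\label{eq:shape}
\F=PQ\,\big(1+O(k^{-1/4})\big).
\end{equation}
This proves the claims on that interval.

Next, \eqref{eq:far} holds for $f$ with $\mu=1$ and $H\lesssim k^C$. Comparing it with \eqref{eq:shape} at a half-integer in $[X-1,X]$ gives $\mathfrak c\gtrsim k^{-C}$. For large $L$, the error in \eqref{eq:far} is therefore $o(\mathfrak c\K)$, uniformly in $x$. By \eqref{eq:K}, for $x\geq X/2$ we have $F''>0$ within a fixed small distance of each integer, and $F>0$ elsewhere. Each of these neighborhoods contains a node, where $F=F'=0$. This proves the claims for $x\geq X$.

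Finally, let $p=iu$ with $2a\leq u\leq1-\delta$. Recall that $1<\ch_1=1+o(1)$. The main term in \eqref{eq:c3} is
\[\frac{1+\sin\pi u}{\cos^2\pi u-\ch_1^2}\quad\text{for $g$ when }s=+,\qquad\frac1{\cos\pi u\mp\ch_1}\quad\text{for $g\pm\tilde g$ when }s=-.\]
These have the asserted signs and modulus at least $\frac13$, while the error is $o(1)$.

\medskip\noindent\textit{Step 4. The inequalities on $[x_\delta,x_1)$ extend to $(0,x_1)$ if $s=+$, and to $[0,x_1)$ if $s=-$.}

Fix $x\leq x_\delta$. Then $\widehat f(x)$ is a positive multiple of $\int_0^\infty F(t)\phi(t)\dd t$, where
\[\phi(t)=\Gamma(k)\Big(\frac2z\Big)^{k-1}J_{k-1}(z)=\prod_{m\geq1}\Big(1-\frac{z^2}{j_m^2}\Big),\qquad z=4\pi\sqrt{xt}.\]
The Bessel zeros satisfy $j_1>k-1$ and $\sum_mj_m^{-2}=1/(4k)$. So $\phi$ is nonincreasing up to its first zero, and $\phi\geq e^{-16\pi^2\delta k}\geq0.9^k$ on $[0,2k]$. After the first zero, $|\phi|\leq0.8^k$, because $|J_{k-1}|\leq1$. In particular,
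\begin{equation}\label{eq:mono}
\phi\geq\phi(x_1)>0\ \text{ on }[0,x_1],\qquad\phi\leq\phi(x_1)\ \text{ on }[x_1,\infty).
\end{equation}
The functions of Step 3 satisfy
\begin{equation}\label{eq:mass}
\int_0^\infty|F|\lesssim k^C,\qquad\int_k^{2k}F\gtrsim k^{-C},\qquad\int_0^{\delta k}|F|\leq\frac{(2\pi\delta k)^k}{k!}\int_0^\infty|F|\leq0.8^k.
\end{equation}
Here we used Step 2, \eqref{eq:shape} and $\|f\|_{L^\infty}\leq\|\widehat f\|_{L^1}$. For $g\pm\tilde g$, the last integral is to be taken for $g\mp\tilde g$, which is the Fourier transform up to sign.

Let $s=+$ and $f=g$. Since $\int F=0$, the value $g(x)$ is a positive multiple of $\int F\cdot(\phi-\phi(x_1))$. The integrand is nonpositive on $[x_\delta,\infty)$. The product formula gives
\[\phi(x_1)-\phi\geq c\min(1,x)\,0.9^k\ \text{ on }[k,2k],\qquad|\phi-\phi(x_1)|\leq C\min(1,x)\ \text{ on }[0,x_\delta].\]
By \eqref{eq:mass}, the integral is negative when $x>0$.

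Let $s=-$, and set $f_\star=-(g+\tilde g)$, so that $\widehat{f_\star}=g-\tilde g$. For $f=g-\tilde g$, Step 3 and \eqref{eq:mass} give $\int F\phi\geq k^{-O(1)}0.9^k-k^{O(1)}0.8^k>0$. Hence $f_\star>0$ on $[0,x_\delta]$. We now know that $f_\star>0$ on $[0,x_1)$ and $f_\star\leq0$ on $[x_1,\infty)$. Moreover $\widehat{f_\star}(0)=f_\star(0)>0$, since $g(0)=0$. By \eqref{eq:mono},
\[\int F_\star\phi\geq\phi(x_1)\int F_\star>0.\]
Thus $\widehat{f_\star}(x)>0$, and Step 4 follows.

\medskip\noindent\textit{Step 5. Optimality and uniqueness.}
The function $g$ competes in the Eigenfunction Problem, with $r(g)=r_1$. Let $f$ be any competitor with $r(f)\leq r_1$. In \eqref{eq:Abel}, the left-hand side is zero and all terms are nonnegative. So $f$ vanishes at every node, and its derivative vanishes at $x_2,x_3,\ldots$ By Step 2, $f$ is a positive multiple of $g$. The zero of $g$ at $x_1$ is simple because $\ell(g)=1$. With Steps 3 and 4, this proves Theorem \ref{thm:min}.

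Let $s=-$. By Steps 3 and 4, $f_\star/f_\star(0)$ satisfies \eqref{eq:LP} with $r=r_1$, and $\widehat{f_\star}-f_\star=2g$. Hence $\mathbb A_{\rm LP}(d)=\mathbb A_-(d)$.

Let $f$ be any radial solution of \eqref{eq:LP} with $r=r_1$. By Theorem \ref{thm:min}, $\widehat f-f$ is a multiple of $g$. Since $\widehat f\geq0\geq f$ on $[x_1,\infty)$, both $f$ and $\widehat f$ vanish at all nodes, doubly for $n\geq2$. So $f+\widehat f\in\mathcal Z_+$, and $\widehat f$ is a linear combination of $g$ and $\tilde g$. These two functions have the same nonzero derivative at $x_1$, while $\widehat f\geq0$ has derivative zero there. Hence $\widehat f$ is a multiple of $g-\tilde g$, and $f=f_\star/f_\star(0)$. This proves Theorem \ref{thm:LP}.

\section{Proofs of Lemmata}\label{sec:lem}

\begin{proof}[Proof of Lemma \ref{lem:out}]
For each $j\geq1$, consider the system
\begin{equation}\label{eq:sys}
\begin{gathered}
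\sum_{n\in\Z}\Psi(\tau+n)=F(j)\e(j\tau),\qquad\sum_{n\in\Z}(\tau+n)\Psi(\tau+n)=-\frac{F'(j)}{2\pi i}\e(j\tau),\\
\Psi(\tau)=\kappa\tau^{-k}\Psi(-1/\tau)\quad\text{for }|\Re\tau|\geq1.
\end{gathered}
\end{equation}
We pose it on the strip $|\Im\tau|\leq\frac14$, cut along $\Re\tau\in\{0,\pm1\}$, with the points $0,\pm1$ removed. The last equation applies on the outer sides of the cuts $\Re\tau=\pm1$. By Poisson summation and \eqref{eq:Phi}, $\Phi$ solves the same system for $\Im\tau>0$, with the right-hand sides summed over $j$.

For $0\leq\Re\tau\leq1$, eliminate $\Psi(\tau-1)$ from the first two equations. For $-1\leq\Re\tau\leq0$, eliminate $\Psi(\tau+1)$. The system becomes an equation $\Psi=D_j+\mathcal L\Psi$ on $|\Re\tau|\leq1$, with $|D_j|\leq C\s_j|\e(j\tau)|$. On the right half,
\[\mathcal L\Psi(\tau)=-\kappa\sum_{n\neq0,-1}(n+1)(\tau+n)^{-k}\,\Psi\Big(\frac{-1}{\tau+n}\Big),\]
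and the formula on the left half is symmetric.

Let $W(\tau)=|1-\tau|^{-2}+2|\tau|^{-2}$ on the right half, and $W(-\tau)=W(\tau)$. We claim that
\begin{equation}\label{eq:W}
\sum_{n\neq0,-1}|n+1|\,|\tau+n|^{-k/2}\,W\Big(\frac{-1}{\tau+n}\Big)\leq W(\tau)-1.
\end{equation}
If $\Re\theta\geq0$ and $|\theta|^2\leq\frac{17}{16}$, then $|1+\theta|^2\geq1+|\theta|^2$, and hence
\[|1+\theta|^{2-k/2}(|\theta|^{-2}+2)\leq|\theta|^{-2}-\tfrac12.\]
Taking $\theta=\tau$ and $\theta=1-\tau$ shows that the terms $n=1$ and $n=-2$ sum to at most $W(\tau)-\frac32$. The other terms sum to $O(2^{-k/2})$. This proves \eqref{eq:W}.

By \eqref{eq:W}, the series $\Psi_j=\sum_{m\geq0}\mathcal L^mD_j$ converges absolutely, and is dominated by $W\sup|D_j|$. It solves \eqref{eq:sys} and is holomorphic off the cuts. By dominated convergence, Cauchy's theorem may be applied to it up to the cuts. Since $\Im(-1/\tau)=\Im\tau/|\tau|^2$ and $2B\leq k/2$, \eqref{eq:W} also gives, for $|\Re\tau|\leq1$,
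\begin{equation}\label{eq:Psi}
|\Psi_j(\tau)|\lesssim\s_jW(\tau)\times\begin{cases}\min(1,(j\Im\tau)^{-B})&\text{if }\Im\tau>0,\\ e^{2\pi j|\Im\tau|}&\text{if }\Im\tau\leq0.\end{cases}
\end{equation}
As $\Phi$ is bounded, $\mathcal L^m\Phi\to0$. Thus $\Phi=\sum_j\Psi_j$ for $\Im\tau>0$. By Fourier inversion, for $l\leq2$,
\begin{equation}\label{eq:inv}
F^{(l)}(x)=\sum_{j\geq1}\int_{\Im\tau=1/(x+4)}(-2\pi i\tau)^l\Psi_j(\tau)\e(-\tau x)\dd\tau.
\end{equation}
By \eqref{eq:Psi} and the last equation of \eqref{eq:sys}, the $j$-th term is
\begin{equation}\label{eq:term}
\lesssim\s_j(x+4)^2\min\big(1,(x+4)^Bj^{-B}\big).
\end{equation}
This proves (a).

For (b), the terms with $j>x$ are acceptable by \eqref{eq:term}. For $j\leq x$ we move the contour down to $\Im\tau=-\frac14$, which requires the jumps of $\Psi_j$.

For $|\theta|\leq\frac14$, put $U(\theta)=\Psi_j(\theta-1)$. The functions $\Psi_j(\theta+n)$ with $|n|\geq2$ are holomorphic in this disc. By \eqref{eq:sys}, so are $\Psi_j(\theta)+2U(\theta)$ and $R(\theta):=U(\theta)-\Psi_j(\theta+1)$, and
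\[|R(\theta)|\lesssim\s_j\max(1,e^{-2\pi j\Im\theta}).\]
Write $R_n(\theta)=\kappa^n(1+n\theta)^{-k}R(\theta/(1+n\theta))$. For $\Re\theta\geq0$, the last equation of \eqref{eq:sys} at $1+\theta$ gives $U(\theta)=R(\theta)+\kappa(1+\theta)^{-k}U(\theta/(1+\theta))$. Iterating this, and the corresponding equation at $-1+\theta$ for $\Re\theta\leq0$, we find
\[U=\sum_{n\geq0}R_n\quad(\Re\theta\geq0),\qquad U=-\sum_{n<0}R_n\quad(\Re\theta\leq0).\]
Viewing these as Riemann sums shows that, as $\theta\to0$ from either side, $\theta U(\theta)$ tends to $R(0)/(k-1)$ if $\kappa=1$, and to $0$ if $\kappa=-1$.

The jump of $U$ across the imaginary axis is $\theta^{-k}J(1/\theta)$, where
\[J(z)=\sum_{n\in\Z}\kappa^n(z+n)^{-k}R\Big(\frac1{z+n}\Big)\qquad(|\Im z|\geq4).\]
This function is holomorphic, satisfies $J(z+1)=\kappa J(z)$, and tends to zero as $|\Im z|\to\infty$. For $\Im z\geq4$, it therefore has an expansion $\sum_{m>0}c_m\e(mz)$, with $m\in\Z$ if $\kappa=1$ and $m\in\frac12+\Z$ if $\kappa=-1$. Estimating on the line $\Im z=1/t$ gives
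\begin{equation}\label{eq:cm}
|J(i/t)|+|c_m|e^{-2\pi m/t}\lesssim\s_jt^{k-1}e^{2\pi jt}\qquad(0<t\leq\tfrac14).
\end{equation}
The expansion in the lower half-plane similarly gives $|J(-i/t)|\lesssim\s_je^{-\pi/t}$.

Now move the contour. The new line contributes $O(\s_je^{-\pi(x-j)/2})$. The parts of the cuts above $\R$ contribute $O(\s_je^{-3x})$, since $x\geq k\log^2k$. At $-1,0,1$ the singular parts are $U,-2U,U$. Hence these three points and the cuts below them contribute a constant multiple of the $l$-th derivative of
\[\sin^2(\pi x)\Big(c_0+\int_0^{1/4}t^{-k}J(i/t)e^{-2\pi xt}\dd t\Big).\]
Here $|c_0|\lesssim\s_j$, and $c_0=0$ if $\kappa=-1$. The mode $m=\frac12$, present only if $\kappa=-1$, contributes $c_{1/2}K(0)\K(x)$ to the integral. By \eqref{eq:cm} with $t=t_j$,
\begin{equation}\label{eq:half}
|c_{1/2}|K(0)\lesssim(k+j)\s_j/\omega(j).
\end{equation}

For the other modes, let $K_1(x)=\max_tt^{-k}e^{-2\pi/t-2\pi xt}$. The maximum is attained at a point $t'_x\geq\sqrt2\,t_x$, so $K_1(x)/K_1(j)\leq(\omega(x)/\omega(j))^{\sqrt2}$. We have
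\[t^{-k}\big|J(i/t)-c_{1/2}e^{-\pi/t}\big|e^{-2\pi xt}\lesssim(k+j)\s_j\frac{K_1(x)}{K_1(j)}.\]
For $t\leq t_j'$, this follows by summing \eqref{eq:cm}, taken at $t_j'$, over $m\geq1$. For $t\geq t_j'$, it follows from \eqref{eq:cm} at $t$ and the inequality $e^{-2\pi(x-j)t_j'}\leq K_1(x)/K_1(j)$.

So the $j$-th term of \eqref{eq:inv}, apart from its $c_0$ and $c_{1/2}$ contributions, is
\[O\big(x\,\s_j(\omega(x)/\omega(j))^{\sqrt2}\big).\]
For $j\leq x/2$ we have $\omega(x)/\omega(j)\leq e^{-c\sqrt{x/k}}$, and for $j>x/2$ we have $\la j\ra^{-A}\lesssim\la x\ra^{-A}$. These errors therefore have an acceptable sum.

If $\mu=0$, the same argument and \eqref{eq:half} dispose of the $c_{1/2}$ contributions. If $\mu=1$, we extend their sum to all $j$, at an acceptable cost by \eqref{eq:half}; its real part defines $\mathfrak c$. Finally, extend the sum of the $c_0$ contributions to all $j$. This gives a constant multiple of $\sin^2\pi x$, which must vanish because $F\in L^1$.
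\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mod}]
Let $\phi$ be holomorphic in the upper half-plane, and set $\psi(\tau)=\tau^{k-2}\phi(-1/\tau)$. Suppose that
\begin{equation}\label{eq:modular}
\phi(\tau+1)=\kappa\phi(\tau),\qquad\psi(\tau+1)-2\psi(\tau)+\psi(\tau-1)=2\kappa\phi(\tau).
\end{equation}
Suppose also that, in vertical strips as $\Im\tau\to\infty$, $\phi$ decays exponentially and $\psi=O(|\tau|^2e^{2\pi m\Im\tau})$. Following \cite{Vi}, define
\[f(x)=\sum_\pm\int_{\mp1}^i\psi(\tau\pm1)\e(\tau x)\dd\tau-2\int_0^i\psi(\tau)\e(\tau x)\dd\tau+2\kappa\int_i^{i\infty}\phi(\tau)\e(\tau x)\dd\tau.\]
The integrands decay exponentially at the cusps, so $f$ is a Schwartz function. Take the Fourier transform under the integrals, and substitute $-1/\tau$ for $\tau$. By \eqref{eq:modular}, this interchanges the first two integrals, and also the last two, with the factor $\kappa i^k$. Thus $\widehat f=\kappa i^kf$. For $x>m$, deforming the contours gives
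\[f(x)=-4\sin^2(\pi x)\int_0^{i\infty}\psi(\tau)\e(\tau x)\dd\tau.\]
So $f$ has the required zeros, and it determines $\phi$. We may pass to real and imaginary parts, so it suffices to count the functions $\phi$.

Let $\mathsf M_w$ be the space of modular forms of weight $w$ for $\mathrm{SL}_2(\Z)$, and let $\Delta$ be the discriminant. Take
\[\phi\in\Delta^{-m}\big(\mathsf M_w\phi_0\oplus\mathsf M_{w-2}\phi_1\oplus\mathsf M_{w-4}\phi_2\big),\]
where
\begin{align*}
w&=12m+4-k,&(\phi_0,\phi_1,\phi_2)&=(1,E_2,E_2^2)&&\text{if }\kappa=1,\\
w&=12m+2-k,&(\phi_0,\phi_1,\phi_2)&=\big(\log(\theta_4^4/\theta_3^4),\ \theta_2^4,\ \theta_3^8-\theta_4^8\big)&&\text{if }\kappa=-1.
\end{align*}
Each triple is linearly independent over the modular forms of level one, so the space has dimension $\lfloor w/4\rfloor+1$.

If $\kappa=1$, then $\psi$ is a quadratic polynomial in $\tau$ with periodic coefficients and leading coefficient $\phi$. This gives \eqref{eq:modular}. If $\kappa=-1$, then the functions $\tau^{-2l}\phi_l(-1/\tau)$ are $\log(\theta_2^4/\theta_3^4)$, $-\theta_4^4$ and $\theta_3^8-\theta_2^8$. Their second differences are $-2\phi_l$, which again gives \eqref{eq:modular}.

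Decay of $\phi$ imposes $m+1$ linear conditions if $\kappa=1$. It imposes $m$ conditions if $\kappa=-1$, since only half-integral powers of $\e(\tau)$ occur. Now $k=8\alpha+4$, or else $k=8\alpha+6$ and $\kappa=-1$. In each case at least $2m-2\alpha$ dimensions remain.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:in}]
The idea is that $\F/P$, which is even in $p$, nearly agrees with a normalized Mellin transform, which has a symmetry under $p\mapsto i-p$. The two symmetries force it to be nearly a rational function of $\cosh\pi p$.

\medskip\noindent\textit{Step 1. The Mellin transform.}
Let $\Gamma^*(w)=\Gamma(w)/(\sqrt{2\pi}\,w^{w-1/2}e^{-w})$. For $0\leq\Im p<1$ and $w=k(1+ip)$, define $M$ by
\[\int_\R\F(y)e^{ikpy}\dd y=(2\pi/w)^{1/2}\,\Gamma^*(w)\,e^{ik\Lambda(p)}M(p).\]
Equivalently,
\[M(p)=\Big(\frac k{2\pi}\Big)^ke^{w\log(w/k)-w-ik\Lambda(p)}\,\Xi(w),\qquad\Xi(w)=\frac{(2\pi)^w}{\Gamma(w)}\int_0^\infty f(x)x^{w-1}\dd x.\]
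The formula for the Fourier transform of a power of the radius gives $\Xi(k-w)=\kappa i^k\Xi(w)$. The exponent above is invariant under $p\mapsto i-p$, as one sees by differentiating and using $e^{\lambda(p)+\lambda(i-p)}=p(p-i)$. Set
\[b=\B\cdot\Big(\frac{\Omega}{p(p-i)}\Big)^{1/2},\qquad N=bM.\]
Then $b$ is bounded, it equals $e^{i\vartheta}(-i\lambda'/(1+ip))^{1/2}$ in the upper half of the thin strip, and
\[N(i-p)=\kappa N(p).\]

Let $B=3A/2$ and $b_1=(B+4)/k$. We need the crude bound
\begin{equation}\label{eq:crude}
|M(p)|\leq(k+|p|)^{O(1)}\|f\|\qquad(b_1\leq\Im p\leq1-b_1).
\end{equation}
For $\Im\tau\leq1$ we have $|\Phi(\tau)|\lesssim\|f\|(\Im\tau)^{-B-3}$. By \eqref{eq:Phi}, $|\Phi(\tau)|\lesssim\|f\||\tau|^{2B+6-k}$ on $\Im\tau=1$. So $F^{(B+5)}=O(\|f\|)$ on $[0,1]$, and hence $|F(x)|\lesssim\|f\|x^{B+5}$ there. This gives \eqref{eq:crude} on the line $\Im p=b_1$. The symmetry of $M$ and the Phragm\'en--Lindel\"of principle give the rest, because $M$ grows at most polynomially for fixed $f$ and $k$.

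For $a\leq u\leq1-\delta$, Fourier inversion gives
\begin{equation}\label{eq:Minv}
\F(y)=\Big(\frac k{2\pi}\Big)^{1/2}\int_{\Im q=u}e^{ik(\Lambda(q)-qy)}\,\frac{\Gamma^*(k+ikq)}{(1+iq)^{1/2}}\,M(q)\dd q.
\end{equation}
At $q=v+iu$, the exponential has modulus $\exp(-k\int_0^u(\Re\lambda(v+it)-y)\dd t)$. The $v$-derivative of this inner integral is $\Im\lambda(v+iu)$. Taking $u=a$ and using \eqref{eq:Pick}, we get
\begin{equation}\label{eq:gap}
|\F^{(l)}(y)|\leq e^{3y-\sqrt k}\|f\|\qquad(y\leq\lambda(ia),\ l\leq2).
\end{equation}
Let $\F_0$ be the entire function obtained by taking $u=b_0$ in \eqref{eq:Minv} and restricting to $|\Re q|\leq10V$. For real $y\leq\lambda(6V)$, the exponential is at most $(7V/|v|)^{kb_0}$ on the omitted part. Hence
\begin{equation}\label{eq:trunc}
|(\F-\F_0)^{(l)}(y)|\leq e^{-ck}\|f\|\qquad(y\leq\lambda(6V),\ l\leq2).
\end{equation}

\medskip\noindent\textit{Step 2. For $|\Re p|\leq V_1$ and $a\leq\Im p\leq4a$,
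\begin{multline}\label{eq:saddle}
e^{ikS(p)}\big(-i\lambda'(p)(1+ip)\big)^{1/2}\F_0(\lambda(p))\\
=M(p)+O\Big(V^Ck^{-1/2}\max_{|q-p|\leq\rho}|M(q)|+e^{-\sqrt k}\|f\|\Big).
\end{multline}
The same formula holds with $\F$ in place of $\F_0$ for $p=iu$, $2a\leq u\leq1-\delta$.}

By symmetry, assume $\Re p\geq0$. For $y=\lambda(p)$, the phase in \eqref{eq:Minv} is $\psi(q)-S(p)$, where $\psi(q)=\int_p^q(\lambda-\lambda(p))$. Along a ray $q=p+te^{i\varphi}$, \eqref{eq:Z} gives
\[\mathrm d\psi=te^{2i\varphi}(q+p)Z\dd t.\]
We join $p$ to the endpoints $\pm10V+ib_0$ as follows.
\begin{itemize}
\item On the right, follow the ray $\varphi=\frac\pi8$ up to height $b_0$, and continue horizontally.
\item On the left, if $\Re p<\Im p$, do the same with $\varphi=\frac{15\pi}{16}$.
\item On the left, if $\Re p\geq\Im p$, follow the ray $\varphi=\frac{5\pi}4$ down to height $b_1$. Continue horizontally to $\Re q=-10V$, and then go up.
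\end{itemize}
On each ray, the argument of $e^{2i\varphi}(q+p)$ lies in $[\frac\pi8,\frac{13\pi}{16}]$. So $\Im\psi\geq cat^2/V^2$ there. At the end of an ascending ray, $\Im\psi\geq cV^{-2}$. By \eqref{eq:Pick}, $\Im\psi$ then loses at most $CaV=CV^{-3}$ at height $b_0$. At height $b_1$ it loses at most $Cb_1\log V$, since $\Im\lambda(p)\geq0$ and $|\Im\lambda(q)|\leq Cb_1/(1+|q|)$. On the vertical segment it increases.

Thus $\Im\psi\gtrapprox1$ on the contour outside $|q-p|\leq\rho/2$. By \eqref{eq:crude}, that part contributes the last term in \eqref{eq:saddle}. Inside the disc, replace the amplitude by its value at $p$, using Cauchy's estimate, and replace $\psi$ by $\frac12\lambda'(p)(q-p)^2$. Both replacements, and Stirling's formula $\Gamma^*=1+O(1/k)$, produce the first error term. The remaining Gaussian integral gives the main term. For $p=iu$, the same computation applies on the line $\Im q=u$, where \eqref{eq:Pick} bounds $\Im\psi$ from below. This completes Step 2.

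We also record that
\begin{equation}\label{eq:side}
|e^{ikS}\F_0|\leq k^{O(1)}\|f\|\qquad(|\Re p|=V_1,\ 0\leq\Im p\leq4a).
\end{equation}
For $\Im p\geq b_1$, use the same contour. For $\Im p<b_1$, use the line at height $b_1$ and two vertical segments. In both cases $\Im\psi\geq-Cb_1\log V$.

\medskip\noindent\textit{Step 3. Approximate reflection.}
The function $G=\F_0/P$ is even and meromorphic for $|\Re p|\leq V_1$ and $|\Im p|\leq4a$. Let $Q_0$ be the function of the form
\begin{equation}\label{eq:Q}
\ch^{(1-\kappa)/2}\sum_{p_n<V_1}\Big(\frac{u_n}{(\ch^2-\ch_n^2)^2}+\frac{u_n'}{\ch^2-\ch_n^2}\Big)
\end{equation}
with the same principal parts as $G$. It is even, and $Q_0(i-p)=\kappa Q_0(p)$. Multiplying \eqref{eq:saddle} by $b$ and using \eqref{eq:P1}, we obtain
\begin{equation}\label{eq:GN}
|G(p)-N(p)|\leq k^{-3/8}\max_{|q-p|\leq\rho}|N(q)|+e^{-\sqrt k/2}\|f\|\qquad(a\leq\Im p\leq4a).
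\end{equation}
Let $\mathcal R=\{|\Re p|\leq V_1+1,\ \frac a2\leq\Im p\leq1-\frac a2\}$. By \eqref{eq:crude}, \eqref{eq:side} and \eqref{eq:P2}--\eqref{eq:P4}, some number $\mathcal M=k^{O(1)}\|f\|$ bounds $N$ and $Q_0$ on $\mathcal R$, and bounds $G$ and $Q_0$ on the segments $|\Re p|=V_1$, $|\Im p|\leq4a$.

Suppose that $\kappa=-1$, and write $v=|\Re p|$. Define
\[\mathfrak Q(v)=\sup_{q\in\mathcal R}e^{-\pi|v-|\Re q||}|Q_0(q)|,\qquad\mathfrak w(v)=k^{-3/8}\mathfrak Q(v)+\mathcal Me^{\pi(v-V_1)}.\]
Then $\mathfrak w(v')\leq e^{\pi|v-v'|}\mathfrak w(v)$. Let $m(u)$ be the supremum of $|N-Q_0|/\mathfrak w$ over the part of $\mathcal R$ where $u\leq\Im p\leq1-u$.

Fix $u\in[a,3a]$. Let $E=G-Q_0$ for $|\Im q|<u$, and $E=N-Q_0$ for $u<\Im q<1-u$, with $|\Re q|\leq V_1$ in both cases. Integrate $\pi E(q)/\sinh\pi(q-p)$ around these two rectangles. The total is $2\pi iE(p)$. Since $G$ is even and $N(q+i)=-N(-q)$, the horizontal sides combine into integrals of $(G-N)(\pm q)$, evaluated at height $u$. By \eqref{eq:GN}, this difference is $\lesssim(1+k^{-3/8}m(u-\rho))\mathfrak w$. On the vertical sides, $|E|\leq2\mathcal M$. Hence
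\[|E(p)|\lessapprox\big(1+k^{-3/8}m(u-\rho)\big)\mathfrak w(v)\]
whenever $v\leq V_1-1$ and $p$ is at distance at least $\rho$ from the horizontal sides. For $v\geq V_1-1$, we trivially have $|N-Q_0|\lesssim\mathfrak w$. Consequently,
\[m(u+\rho)\leq O(V^C)+k^{-1/3}m(u-\rho).\]
Start from $m(a)\leq2e^{\pi V_1}$ and iterate $\lfloor V/4\rfloor$ times. This gives $m(3a/2)\lessapprox1$. One more application, with $u=3a$, bounds $G-Q_0$. We conclude that, for $v\leq V+3$,
\begin{equation}\label{eq:refl}
\left.\begin{array}{ll}|G-Q_0|&\text{on }|\Im p|\leq2a\\[2pt]|N-Q_0|&\text{on }\frac32a\leq\Im p\leq1-\frac32a\end{array}\right\}\ \leq\ k^{-1/3}\mathfrak Q(v)+e^{-10V}\|f\|.
\end{equation}

\medskip\noindent\textit{Step 4. Proof of (a).}
Let $Q$ be the function of the form \eqref{eq:Q} for which $PQ$ and $\F$ have the same values and derivatives at the nodes with $p_n<V_1$. Then
\begin{equation}\label{eq:split}
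\F=PQ+P(G-Q_0)+E_0,\qquad E_0=\F-\F_0+P(Q_0-Q).
\end{equation}
By \eqref{eq:trunc}, $E_0$ is $O(e^{-ck}\|f\|)$ in $C^2[\lambda(2ia),\lambda(V_1)]$. The same bound holds for $Q_0-Q$ on $\mathcal R$ and on $|\Re p|=V_0$. Since $E_0$ has double zeros at the nodes, the lower bounds for $P$ show that $E_0/P=O(e^{-ck}\|f\|)$ as well. All this holds for either $\kappa$.

Let $\kappa=-1$. By \eqref{eq:P3}, \eqref{eq:P4} and Cauchy's estimate, the coefficients of $Q$ satisfy
\[|u_n|\lessapprox\sigma_nh_nk^{-1}e^{3\pi p_n},\qquad|u_n'|\lessapprox\sigma_nk^{-1}e^{\pi p_n}.\]
Now use $\ch^2-\ch_n^2=\sinh\pi(p-p_n)\sinh\pi(p+p_n)$ and \eqref{eq:Z}. On $\mathcal R$, the $n$-th term of $Q$ is $\lessapprox\sigma_nk^{-1}e^{-\pi|v-p_n|}$. In the thin strip, for $v\leq V_1$, it is
\[\lessapprox\frac{\sigma_n}k\,e^{-\pi|v-p_n|}\Big(\frac{h_n}{|y-y_n|^2}+\frac1{|y-y_n|}\Big).\]
Combine these bounds with \eqref{eq:P4} and \eqref{eq:refl}, on the boundary of the complex $ch_m$-neighborhood of $I_m\cap[\lambda(ia),\infty)$. Cauchy's estimate then bounds the first two terms of \eqref{eq:split} as claimed in (a). The rest of $I_1$ is covered by \eqref{eq:gap}.

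\medskip\noindent\textit{Step 5. Proof of (b).}
By Step 4 and \eqref{eq:refl}, $|N|\lessapprox1/k$ for $v\leq V+3$ and $\frac32a\leq\Im p\leq\frac12$. For $v=V_0$, both $N$ and $G$ are $O(e^{-2V})$ in the ranges of \eqref{eq:refl}. By \eqref{eq:gap} and \eqref{eq:trunc}, we may replace $\F$ by $\F_0$ in (b), and start the integral at $\lambda(2ia)$.

Let $\mathcal C$ be the positively oriented boundary, in the $y$-plane, of the region $v\leq V_0$, $|\Im p|\leq2a$. The Wronskian of $\Ai$ and $\Bi$ is $1/\pi$, so $(\Bi/\Ai)(-\zeta)$ has residue $h_n^*/\pi$ at $y_n^*$. Therefore
\[\sum_{p_n<V_0}h_n^*\F_0(y_n^*)-\int_{\lambda(2ia)}^{\lambda(V_0)}\F_0\dd y=\frac1{2i}\int_{\mathcal C}\F_0\cdot\Big(\frac{\Bi}{\Ai}(-\zeta)\pm i\Big)\dd y,\]
where the sign is that of $\Im y$. On the part $v=V_0$, the Airy asymptotics show that $P$ times the bracket is $\lessapprox1$. So this part contributes $O(e^{-V})$. On the part $\Im p=2a$, they show that the bracket is $2e^{i(kS+\vartheta)}(1+O(V^C/k))$. By \eqref{eq:saddle}, this part contributes
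\[-\int_{-V_0+2ia}^{V_0+2ia}N(p)\dd p+O(V^Ck^{-3/2}).\]
Move the path to $\Im p=\frac12$, at a cost $O(e^{-2V})$. There the integral vanishes, because $N(i-p)=-N(p)$.

\medskip\noindent\textit{Step 6. Proof of (c).}
Here $Q=\ell Q_\kappa$. We claim that, in the regions of \eqref{eq:refl},
\begin{equation}\label{eq:last}
|G-Q_0|,\ |N-Q_0|\lesssim k^{-1/4}|\ell|e^{-\pi v}+e^{-5V}\|f\|+k\,\mathfrak m.
\end{equation}
If $\kappa=-1$, this follows from \eqref{eq:refl}, since $\mathfrak Q(v)\lessapprox|\ell|e^{-\pi v}+e^{-ck}\|f\|$.

If $\kappa=1$, set
\[\ch_0=\cosh\pi V_0,\qquad\chi=\frac{\ch_0\ch}{\ch^2-\ch_0^2},\qquad C_0=(G-Q_0)(V_0).\]
Then $|C_0|\lessapprox\mathfrak m+|\ell|e^{-2\pi V}+e^{-ck}\|f\|$. The argument of Step 3 applies to the triple $\chi G$, $\chi N$, $\chi(Q_0+C_0)$. Indeed, $\chi$ is even, $\chi(i-p)=-\chi(p)$, and $\chi(G-Q_0-C_0)$ has no poles. Also, $\chi$ varies by a bounded factor on the discs in \eqref{eq:GN}. Since $|\chi|\lessapprox e^{-\pi|v-V|}$ on $\mathcal R$, the new function $\mathfrak Q$ satisfies
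\[\mathfrak Q(v)\lessapprox e^{\pi(v-V)}\big(|\ell|e^{-2\pi v}+|C_0|\big)+e^{-ck}\|f\|.\]
For $v\leq V+3$, we have $|\chi|\gtrsim e^{\pi(v-V)}$ outside a small fixed disc about $i/2$. Dividing \eqref{eq:refl} by $\chi$, and using the maximum principle in that disc, gives \eqref{eq:last}.

Now \eqref{eq:c2} follows from \eqref{eq:split} and \eqref{eq:last}. Estimate \eqref{eq:c1} follows from Cauchy's estimate as in Step 4, together with \eqref{eq:gap}. Finally, $|b/\B|\approx1$ within distance $\rho$ of the segment $i[2a,1-\delta]$, and $b/\B>0$ on it. By \eqref{eq:last},
\[(b/\B)M=\ell Q_\kappa/\B+O(\mathfrak e(0))\]
there. When $s=+$, we again use the maximum principle near $i/2$, the common zero of $\B$, $N$ and $Q_-$. Inserting this into \eqref{eq:saddle} for $p=iu$ proves \eqref{eq:c3}, with
\[\varpi(u)=e^{ikS(iu)}\big(-i\lambda'(iu)(1-u)\big)^{1/2}\,(b/\B)(iu)>0.\qedhere\]
\end{proof}

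\begin{thebibliography}{99}

\bibitem{ACHLT} N. Afkhami-Jeddi, H. Cohn, T. Hartman, D. de Laat and A. Tajdini, \emph{High-dimensional sphere packing and the modular bootstrap}, J. High Energy Phys. (2020), no. 12, 066.

\bibitem{BCK} J. Bourgain, L. Clozel and J.-P. Kahane, \emph{Principe d'Heisenberg et fonctions positives}, Ann. Inst. Fourier \textbf{60} (2010), 1215--1232.

\bibitem{CE} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. \textbf{157} (2003), 689--714.

\bibitem{CG} H. Cohn and F. Gon\c calves, \emph{An optimal uncertainty principle in twelve dimensions via modular forms}, Invent. Math. \textbf{217} (2019), 799--831.

\bibitem{CKMRV17} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, \emph{The sphere packing problem in dimension 24}, Ann. of Math. \textbf{185} (2017), 1017--1033.

\bibitem{CKMRV22} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, \emph{Universal optimality of the $E_8$ and Leech lattices and interpolation formulas}, Ann. of Math. \textbf{196} (2022), 983--1082.

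\bibitem{FGH} A. S. Feigenbaum, P. J. Grabner and D. P. Hardin, \emph{Eigenfunctions of the Fourier transform with specified zeros}, Math. Proc. Cambridge Philos. Soc. \textbf{171} (2021), 329--367.

\bibitem{GOR} F. Gon\c calves, D. Oliveira e Silva and J. P. G. Ramos, \emph{On regularity and mass concentration phenomena for the sign uncertainty principle}, arXiv:2003.10765.

\bibitem{GOS} F. Gon\c calves, D. Oliveira e Silva and S. Steinerberger, \emph{Hermite polynomials, linear flows on the torus, and an uncertainty principle for roots}, J. Math. Anal. Appl. \textbf{451} (2017), 678--711.

\bibitem{HMR} T. Hartman, D. Maz\'a\v c and L. Rastelli, \emph{Sphere packing and quantum gravity}, J. High Energy Phys. (2019), no. 12, 048.

\bibitem{Lee} S. Lee, \emph{Positive quasimodular forms and the sign uncertainty principle}, arXiv:2608.15415.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

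\bibitem{OAI1} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, preprint, 2026.

\bibitem{OAI2} OpenAI, \emph{A sharp Fourier certificate for planar circle packing}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{RS} J. P. G. Ramos and M. Sousa, \emph{Perturbed interpolation formulae and applications}, arXiv:2005.10337.

\bibitem{Vi} M. Viazovska, \emph{The sphere packing problem in dimension 8}, Ann. of Math. \textbf{185} (2017), 991--1015.

\end{thebibliography}

\end{document}
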